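\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{defn}[Th]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\RR}{\mathcal{R}_\theta}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\sw}{\varsigma_{\mathrm{wave}}}
\newcommand{\sm}{\varsigma_{\mathrm{MH}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak}
\DeclareMathOperator{\supp}{supp}

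\title[Arithmetic regularity thresholds]{Regularity of wave propagators and spectral multipliers on two-step groups: arithmetic thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the loss of derivatives in $L^1$ for the wave equation of a sub-Laplacian, and the sharp order of smoothness in the associated Mihlin--H\"ormander theorem, can be Diophantine quantities. On one fixed two-step stratified group, for a family of sub-Laplacians with coefficients $\theta\in(0,\infty)^4$, both numbers equal $75/2+1/(2\widehat\omega(\theta)+4)$, where $\widehat\omega$ is the uniform exponent of Diophantine approximation. They therefore fill an interval and are discontinuous at every $\theta$. We also find all the values taken on two-step groups by the ratio of the multiplier threshold to the topological dimension: they form the interval $[1/2,1)$.
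\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the regularity of the propagator $e^{it\sqrt L}$ and of the spectral multipliers $F(L)$, where
\[
L=-(X_1^2+\dots+X_{d_1}^2)
\]
is a sub-Laplacian on a stratified Lie group $G$. Thus the $X_j$ are left-invariant and form a basis of the first layer of the Lie algebra. Let $d$ and $Q$ be the topological and the homogeneous dimension of $G$. The \emph{wave threshold} $\sw(L)$ is the infimum of the $s$ such that
\begin{equation}\label{wave}
\|e^{it\sqrt L}\chi(L)\|_{L^1\to L^1}\le C_\chi\, t^s,\qquad t\ge1,\quad \chi\in\mathcal C_c^\infty(0,\infty).
\end{equation}
By scaling, this is the number of derivatives that the wave equation loses in $L^1$ or $L^\infty$ at a fixed time. The \emph{multiplier threshold} $\sm(L)$ is the infimum of the $s>1/2$ such that
\[
\|F(L)\|_{L^1\to L^{1,\infty}}\le C\sup_{r>0}\|F(r\,\cdot)\chi\|_{H^s(\R)}
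\]
for a fixed non-zero $\chi\in\mathcal C_c^\infty(0,\infty)$.

For an elliptic operator the propagator is a Fourier integral operator, and the theorem of A.~Seeger, C.~Sogge and E.~M.~Stein \cite{SSS} gives a loss of $(d-1)|1/p-1/2|$ derivatives in $L^p$. A.~Castro, A.~Israelsson and W.~Staubach \cite{CIS} extended that theorem to amplitudes in the general classes $S^m_{\rho,\delta}$; see also \cite{IMS}. In these results the admissible order is an explicit function of $p$, the dimension, the rank of the phase and the type $(\rho,\delta)$. Among the motivations named in \cite{CIS} is analysis on nilpotent groups beyond the Heisenberg group. The basic question there is what replaces the Seeger--Sogge--Stein order.

M.~Christ \cite{Ch} and G.~Mauceri and S.~Meda \cite{MaMe} proved that $\sm\le Q/2$. D.~M\"uller and Stein \cite{MS94} and W.~Hebisch \cite{He} found that $\sm=d/2$ on Heisenberg and related groups. The same value was obtained for further two-step groups in \cite{M15,MM14}, and recently for the Engel group by Z.~Han and Z.~Yang \cite{HY}. The equality $\sw=(d-1)/2$ holds on Heisenberg, Heisenberg-type and M\'etivier groups \cite{MS99,MSe,MM24}, and the Euclidean values are always lower bounds \cite{MMN}. For an arbitrary two-step group, A.~Martini and M\"uller \cite{MM16} showed that
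\begin{equation}\label{MM}
d/2\le\sm(L)<Q/2,
\end{equation}
and in \cite{MM24} they record the determination of the thresholds as an open problem, already in step two.

Our first result says that the answer to this problem involves number theory. For $\theta\in(0,\infty)^4$, let $\widehat\omega(\theta)\in[3,\infty]$ be the supremum of the $\omega$ such that the system
\[
0<|N|\le X,\qquad |N\cdot\theta|\le X^{-\omega}
\]
has a solution $N\in\Z^4$ for \emph{every} large $X$. We exhibit a two-step group of dimension $70$, with sub-Laplacians $\mathscr L_\theta$ whose coefficients are $\theta_1,\dots,\theta_4$ and $1$, for which
\begin{equation}\label{main}
\sw(\mathscr L_\theta)=\sm(\mathscr L_\theta)=\frac{75}{2}+\frac1{2\,\widehat\omega(\theta)+4}.
\end{equation}
This is Theorem \ref{thm:main}. Every value in $[37.5,\,37.6]$ is taken on a dense set of $\theta$. A semialgebraic function is continuous on a dense open set, so no formula that is semialgebraic in the coefficients of the operator can compute the thresholds. This rules out formulas built from the ranks and dimensions of finitely many algebraic objects.

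Our second result, Theorem \ref{thm:range}, describes the possible size of the threshold. Since $Q<2d$ in step two, \eqref{MM} confines $\sm/d$ to $[1/2,1)$. We prove that \emph{every} number in this interval occurs. In particular, the exponent $Q/2$ of Christ and Mauceri--Meda cannot be replaced by $cQ$ for any $c<1/2$. We do not treat the endpoint exponents or the exact loss for $1<p<2$, and we do not claim that the dimension $70$ is minimal.

The mechanism behind \eqref{main} is the following. At a central frequency that is close to a matrix of rank two and size $1/R$, the operator contains a harmonic oscillator with frequencies $\theta_l/R$. After time $T$, the level $N\in\Z^4$ of this oscillator, $|N|\lesssim R$, occupies an interval of length $R^2$ in one central coordinate. Two such intervals are $2T|(N-N')\cdot\theta|$ apart, and the $L^1$-norm records whether they overlap. On a Heisenberg group this effect is hidden by the contribution of lower central frequencies. In our group the plane of the oscillator can rotate, and this amplifies the effect until it dominates.

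Several ingredients come from earlier work. The pairing of frequency pieces with sets of influence follows \cite{SSS,CIS}. The control of the first layer by left- and right-invariant derivatives goes back to \cite{He}. From \cite{MM16} we take the use of Mehler's formula for lower bounds, and a non-degeneracy result. Lemma \ref{lem:khin} is a version of A.~Khintchine's construction of singular vectors \cite{Kh}. That $\widehat\omega$ takes all values in $[3,\infty]$ is known, see \cite{Mar}.

Section \ref{sec:prel} collects definitions and basic estimates. Section \ref{sec:loc} contains the localisation lemmas. In Section \ref{sec:dec} we decompose the Schr\"odinger kernel and bound its $L^1$-norm from above, and in Section \ref{sec:test} we build the test functions for the matching lower bound. Formula \eqref{main} is proved in Section \ref{sec:Lp}, and the range of the threshold is determined in Section \ref{sec:range}.

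\section{Preliminaries}\label{sec:prel}

Throughout, $T$ is a large parameter, $z:=1-iT$, and $\eps>0$ is small. Constants implicit in $\lesssim$ and $\approx$ may depend on the group, the sub-Laplacian, $\eps$, fixed cut-offs and orders of differentiation, but never on $T$. We write $A\lessapprox B$ if $A\lesssim T^{C\eps}B$ with $C$ independent of $\eps$. A quantity is \emph{negligible} if it is $O(T^{-M})$ for every $M$. A function is \emph{negligible in $\mathscr S$} if each of its Schwartz seminorms is negligible. An operator norm without subscript is the norm on $L^1$, which equals the $L^1$-norm of the convolution kernel.

We use three standard facts about a sub-Laplacian $L$. First, $\|F(rL)\|$ does not depend on $r>0$. Second, the kernel of $F(L)$ is a Schwartz function depending continuously on $F\in\mathscr S(\R)$ \cite{Hu}. Third, if $p_\zeta$ denotes the kernel of $e^{-\zeta L}$ and $|g|$ is a homogeneous norm, then \cite{CS}
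\begin{equation}\label{gauss}
|p_{1-is}(g)|\lesssim\exp\big(-c|g|^2/(1+s^2)\big),\qquad s\in\R .
\end{equation}

\begin{defn}
The \emph{Schr\"odinger exponent} of $L$ is
\[
\sigma(L):=\limsup_{T\to\infty}\frac{\log\|p_{1-iT}\|_1}{\log T}.
\]
\end{defn}

For $F_t(\lambda):=e^{it\sqrt\lambda}\chi(\lambda)$ as in \eqref{wave}, Fourier inversion gives
\begin{equation}\label{subord}
F_t(\lambda)=\int_\R a_t(s)\,e^{-(1-is)\lambda}\dd s,\qquad |a_t(s)|\lesssim(1+|s|/t)^{-M}\quad\text{for all }M.
\end{equation}

\begin{Lem}\label{lem:compare}
$(i)$ One has $\sw(L)\le\sm(L)\le\sigma(L)+1/2$.

$(ii)$ Let $\beta\in\mathcal C_c^\infty(0,\infty)$ be real and non-zero, and let $s>0$. If $\|e^{iTL}\beta(L)\|\lesssim T^s$ for $T\ge1$, then $\sigma(L)\le s$.
\end{Lem}

\begin{proof}
$(i)$ Let $s>\sm(L)$ and $1<p<2$. By interpolation $F_t(L)$ has norm $O(t^s)$ on $L^p$. Its kernel $K$ is the image under $F_t(L)$ of a fixed Schwartz function, so $\|K\|_p\lesssim t^s$. By \eqref{gauss} and \eqref{subord}, $K$ has $L^1$-norm $O(1)$ on $\{|g|>t^2\}$. H\"older's inequality gives $\|K\|_1\lesssim t^{s+2Q/p'}$, and we let $p\to1$.

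If $\supp F\subset[-1,1]$, then Fourier inversion for $F(\lambda)e^\lambda$ and the Cauchy--Schwarz inequality give $\|F(L)\|\lesssim\|F\|_{H^s}$ for every $s>\sigma(L)+1/2$. Such an estimate implies $\sm(L)\le s$; see \cite[Theorem 4.6]{M12} and \cite[Section 1]{MM16}.

$(ii)$ For $\lambda\geq0$ write $1=\beta_0(T\lambda)+c\int_{1/T}^\infty\beta(\lambda/r)^2\dd r/r$ with $\beta_0\in\mathcal C_c^\infty(\R)$. After scaling each term we find $\|p_z\|_1\lesssim1+\int_{1/T}^\infty(rT)^se^{-cr}\dd r/r\lesssim T^s$.
\end{proof}

\begin{Lem}\label{lem:nonstat}
Let $\Lambda\ge1$, let $a\in\mathcal C_c^\infty$ and let $\Phi$ be real. Suppose that on $\supp a$ one has $|\partial^\alpha a|\lesssim\Lambda^{|\alpha|}$ for all $\alpha$, and $|\partial^\alpha\Phi|\lesssim\Lambda^{|\alpha|}$ for $|\alpha|\ge2$. Then for every $M$
\[
\Big|\int e^{i\Phi}a\Big|\lesssim\int_{\supp a}(1+|\nabla\Phi|/\Lambda)^{-M}.
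\]
\end{Lem}

\begin{proof}
Rescale to $\Lambda=1$ and integrate by parts with $(1+|\nabla\Phi|^2)^{-1}(1-i\nabla\Phi\cdot\nabla)$.
\end{proof}

We also use stationary phase with parameters \cite[Section 1.1]{So}. Suppose that $\Phi(y_0,\cdot)$ has a non-degenerate critical point $\xi_0\in\R^k$, and that the amplitudes $a_\lambda$ are bounded in $\mathcal C^\infty$ and supported near $\xi_0$. Then for $y$ near $y_0$
\[
\lambda^{k/2}\int e^{i\lambda\Phi(y,\xi)}a_\lambda(y,\xi)\dd\xi=A_\lambda(y)\,e^{i\lambda\Phi(y,\xi(y))}.
\]
Here $\xi(y)$ is the critical point, the $A_\lambda$ are bounded in $\mathcal C^\infty$, and $A_\lambda(y)=c(y)a_\lambda(y,\xi(y))+O(\lambda^{-1})$ with $c(y)\neq0$.

\begin{defn}\label{def:group}
For $n$ even and $h\ge1$, let $G_{n,h}:=(\R^n)^h\times\so(n)$, with the product
\[
(x,u)(\tilde x,\tilde u):=\Big(x+\tilde x,\ u+\tilde u+\frac12\sum_{l=1}^hx^l\wedge\tilde x^l\Big),\qquad(\xi\wedge\eta)_{ab}:=\xi_a\eta_b-\xi_b\eta_a .
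\]
Its dimension is $d=nh+n(n-1)/2$. Let $X^l_a$ be the left-invariant vector field that equals $\partial/\partial x^l_a$ at the origin. For $\theta\in(0,\infty)^h$ put
\[
L_\theta:=-\sum_{l=1}^h\theta_l\sum_{a=1}^n(X^l_a)^2 .
\]
\end{defn}

The group $O(n)$ acts on $G_{n,h}$ by the automorphisms $k\cdot(x,u)=(kx,kuk^{-1})$, which preserve $L_\theta$. We set $\la\mu,u\ra:=\sum_{a<b}\mu_{ab}u_{ab}$ and $f^\mu(x):=\int f(x,u)e^{-i\la\mu,u\ra}\dd u$, and we denote by $\chi(D_u)$ the corresponding Fourier multipliers. By \eqref{gauss}, $p_z$ has negligible $L^1$-norm outside the $O(n)$-invariant set
\[
\BB:=\{|x|\le T^{1+\eps},\ |u|\le T^{2+\eps}\}.
\]

Let $J:=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Every $\mu\in\so(n)$ is conjugate to a normal form $\bigoplus_jb_jJ$ with $b_1(\mu)\ge\dots\ge b_{n/2}(\mu)\ge0$. If $P_j$ are the projections onto the corresponding planes, Mehler's formula \cite[Proposition 4]{MM16} reads
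\begin{equation}\label{mehler}
p_z^\mu(x)=\prod_jq_z(b_j,P_jx),\quad
q_z(b,y):=\prod_{l=1}^h\frac{b}{4\pi\sinh(z\theta_lb)}\,e^{-\frac b4\coth(z\theta_lb)|y^l|^2}.
\end{equation}
Let $\ell_k(s):=L_k(s)e^{-s/2}$, where $L_k$ are the Laguerre polynomials. Their generating function gives, for $b>0$,
\begin{equation}\label{laguerre}
\begin{gathered}
q_z(b,y)=\sum_{N\in\mathbb N_0^h}e^{-zb\lambda_N}\Phi_N(b,y),\\
\lambda_N:=\sum_l\theta_l(2N_l+1),\qquad
\Phi_N(b,y):=\prod_l\frac b{2\pi}\,\ell_{N_l}\Big(\frac{b|y^l|^2}2\Big).
\end{gathered}
\end{equation}
The functions $\Phi_N(b,\cdot)$ are orthogonal in $L^2(\R^{2h})$, with squared norm $(b/2\pi)^h$. Since $|\ell_k|\le1$ and $2s\ell_k'=(k+1)\ell_{k+1}-\ell_k-k\ell_{k-1}$, we have
\begin{equation}\label{lagder}
|(b\partial_b)^j\Phi_N(b,y)|\lesssim b^h(1+|N|)^j .
\end{equation}

\begin{Lem}\label{lem:deriv}
If $K$ is the kernel of $F(L_\theta)e^{-L_\theta/2}$, then for all $\alpha,\beta,M$
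\[
\|(\mu x)^\alpha\partial_x^\beta K^\mu\|_{L^2_x\cap L^\infty_x}\lesssim\|F\|_\infty(1+|\mu|)^{-M}.
\]
\end{Lem}

\begin{proof}
On the Fourier side, $X^l_a$ and its right-invariant counterpart become $\partial/\partial x^l_a\mp\frac i2(\mu x^l)_a$. Since $K=(F(L_\theta)p_{1/4})*p_{1/4}$, the function in question is a finite sum of terms $((F(L_\theta)f_1)*f_2)^\mu$, with fixed $f_1,f_2\in\mathscr S$. Such a term is dominated by the Euclidean convolution of $|(F(L_\theta)f_1)^\mu|$ and $|f_2^\mu|$. The first factor has $L^2$-norm at most $\|F\|_\infty\|f_1^\mu\|_2$, and Young's inequality finishes the proof.
\end{proof}

For $h=4$ the arithmetic enters through the function
\[
\RR(T):=\min_{N\in\Z^4\setminus\{0\}}\max\big(|N|,\ (T|N\cdot\theta|)^{1/2}\big).
\]
Dirichlet's theorem gives $1\le\RR(T)\lesssim T^{1/5}$. For $\kappa>0$ and $X=T^\kappa$, the inequality $\RR(T)\le T^\kappa$ means that some $N$ satisfies $0<|N|\le X$ and $|N\cdot\theta|\le X^{2-1/\kappa}$. Hence
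\begin{equation}\label{limsup}
\limsup_{T\to\infty}\frac{\log\RR(T)}{\log T}=\frac1{\widehat\omega(\theta)+2}.
\end{equation}

\begin{Lem}\label{lem:cover}
Let $h=4$ and $X\ge1$. Then $\{\lambda_N:|N|\le X\}$ is covered by $O(X^3\RR(T))$ intervals of length $X^2/T$.
\end{Lem}

\begin{proof}
This is trivial if $X\le\RR(T)$. Otherwise let $N_0$ realise the minimum defining $\RR(T)$. Choose a maximal set $\mathcal F$ of indices $|N|\le X$ for which the numbers $N\cdot\theta$ are more than $X^2/T$ apart. For $|j|\le X/\RR(T)$ we have $|jN_0\cdot\theta|\le X^2/T$. The points $N+jN_0$, with $N\in\mathcal F$ and $0\le j\le X/\RR(T)$, are therefore distinct. They have length at most $2X$, so $\#\mathcal F\cdot X/\RR(T)\lesssim X^4$.
\end{proof}

\section{Reduction and localisation}\label{sec:loc}

For $n\geq 4$, split $\R^n=W\oplus V$, where $W$ is the first coordinate plane and $\dim V=m:=n-2$. Accordingly we write
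\[
x=(y,x'),\qquad u=\begin{pmatrix}wJ&v\\-v^{\mathsf T}&u'\end{pmatrix}.
\]
We regard $(y,w)$ as a point of $G_{2,h}$ and $(x',u')$ as a point of $G_{m,h}$. The heat kernels of $L_\theta$ on these groups are denoted by $p^W$ and $p^V$. Put
\[
\Av f(g):=\int_{O(n)}f(k\cdot g)\dd k .
\]
By \eqref{mehler}, $\int p_\zeta\dd v=p^W_\zeta\otimes p^V_\zeta$. Since $p_\zeta$ is $O(n)$-invariant, for Schwartz functions $\phi_W(y,w)$ and $\phi_V(x',u')$ we get
\begin{equation}\label{pairing}
\la p_\zeta,\Av(\phi_W\otimes\phi_V)\ra=\la p^W_\zeta,\phi_W\ra\,\la p^V_\zeta,\phi_V\ra,\qquad\operatorname{Re}\zeta>0 .
\end{equation}
The first lemma shows that averaging localises the variable $v$.

\begin{Lem}\label{lem:average}
Let $T^{-\eps}\le R\le T$ and
\[
f(x,u)=\iint e^{i(bw+\la\mu',u'\ra)}a(b,\mu',x)\dd b\dd\mu'.
\]
Assume that $a$ is supported where $1/2\le Rb\le2$ and $\|\mu'\|\le1/(4R)$, and that $|\partial_x^\alpha a|\lesssim T^C$ with $C$ independent of $\alpha$. Let $\Theta(v):=\Theta_0(v/(T^{1+2\eps}R))$, where $\Theta_0\in\mathcal C_c^\infty$ equals $1$ on the unit ball. Then $\Av f-\Av(f\Theta)$ is negligible, uniformly on $\BB$.
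\end{Lem}

\begin{proof}
Fix $(x,u)\in\BB$ and $\mu=bJ\oplus\mu'$. Consider the integral over $O(n)$ with phase $\Phi(k)=\la\mu,kuk^{-1}\ra$ and amplitude $a(b,\mu',kx)(1-\Theta(v_k))$, where $v_k$ is the off-diagonal block of $kuk^{-1}$. On the support of the amplitude,
\[
|\nabla\Phi|\approx|[\mu,kuk^{-1}]|\gtrsim|bJv_k-v_k\mu'|\ge|v_k|/(4R)\gtrsim T^{1+2\eps}.
\]
All derivatives of $\Phi$ are $O(T^{2+2\eps})$, and the derivatives of order $j$ of the amplitude are $O(T^CT^{(1+\eps)j})$. Now apply Lemma \ref{lem:nonstat} in finitely many charts, with $\Lambda=T^{1+\eps}$.
\end{proof}

\begin{defn}
Let $\bR=(R_1,\dots,R_{n/2})$ with $T^{-\eps}\le R_1\le\dots\le R_{n/2}\le T$, and put $r_{2j-1}:=r_{2j}:=R_j$. Define
\begin{align*}
E_\bR&:=\{\mu:\ 1/2\le R_j(b_j(\mu)+1/T)\le3\text{ for all }j\},\\
S_\bR&:=\{(x,u):\ |x^l_a|\le r_a,\ |u_{ab}|\le T\min(r_a,r_b)\text{ for all }l,a,b\}.
\end{align*}
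We write $S_\bR^*$ for the Euclidean dilate $T^{4\eps}S_\bR$.
\end{defn}

\begin{Lem}\label{lem:influence}
Let $n\geq2$. Suppose that $\chi$ is supported in $E_\bR$ and that $|\partial^\alpha\chi|\lesssim T^{|\alpha|}$. Then $\chi(D_u)p_z$ has negligible $L^2$-norm outside $O(n)\cdot S_\bR^*$.
\end{Lem}

\begin{proof}
Use a partition of unity with $O(T^C)$ terms, and a rotation. We may then assume that $\chi$ is supported within $1/T$ of a point $\mu_0\in E_\bR$ which is in normal form. We show that $K:=\chi(D_u)p_z$ has negligible $L^2$-norm outside $S_\bR^*$. Put
\[
f:=\chi(D_u)p_{1/2},\qquad U(\tau):=\frac{\sin\tau\sqrt{L_\theta}}{\sqrt{L_\theta}}f,\qquad e(\tau):=|\partial_\tau U|^2+\sum_{l,a}\theta_l|X^l_aU|^2 .
\]
Fix an integer $P\geq1$, and let $\|\cdot\|_\tau$ be the norm of $L^{2P}(e(\tau)\dd g)$. For a real polynomial $\phi$, the local conservation of energy gives $|\partial_\tau\int\phi^{2P}e|\lesssim\int|\phi|^{2P-1}\sum|X^l_a\phi|\,e$. By H\"older's inequality,
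\begin{equation}\label{energy}
\|\phi\|_\tau\lesssim\|\phi\|_0+|\tau|\sup_{|s|\le|\tau|}\sum_{l,a}\|X^l_a\phi\|_s .
\end{equation}
As $e(0)=|f|^2$ and $\int e(\tau)=\|f\|_2^2\lesssim1$, we obtain $\|x\|_\tau\lesssim1+|\tau|$.

On $\supp\chi$ we have
\[
|x^l_a|/r_a\lesssim|\mu_0x|+|x|/T\lesssim|\mu x|+|x|/T.
\]
Plancherel's theorem in $u$ and Lemma \ref{lem:deriv} therefore give
\[
\|x^l_a/r_a\|_\tau^P\lesssim(1+|\tau|)+T^{-P}(1+|\tau|)^P\lesssim T(1+|\tau|/T)^P .
\]
For $a<b$ let $\phi_{ab}:=u_{ab}+\frac12\sum_lx^l_ax^l_b$. Its only non-zero horizontal derivatives are $X^l_b\phi_{ab}=x^l_a$. Moreover $\|\phi_{ab}\|_0\lesssim T\le T^{1+\eps}r_a$, because the kernel of $\chi(D_u)$ is an $L^1$-normalised bump at scale $T$. Thus \eqref{energy} yields
\[
\|\phi_{ab}/(T^{1+\eps}r_a)\|_\tau^P\lesssim T(1+|\tau|/T)^{2P}.
\]

Finally, with $z':=z-1/2$,
\[
K=(4\pi z')^{-1/2}\int_\R e^{-\tau^2/(4z')}\,\partial_\tau U\dd\tau,\qquad|e^{-\tau^2/(4z')}|\le e^{-c\tau^2/T^2}.
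\]
Hence $\|(x^l_a/r_a)^PK\|_2+\|(\phi_{ab}/(T^{1+\eps}r_a))^PK\|_2\lesssim T^{3/2}$ for every $P$. So $K$ has negligible $L^2$-norm outside the set where all $|x^l_a|\le T^\eps r_a$ and all $|\phi_{ab}|\le T^{1+2\eps}r_a$. Since $r_b\le T$, this set lies in $S^*_\bR$.
\end{proof}

\begin{Lem}\label{lem:volume}
Let $n\geq4$ and $\mathcal V_\bR:=T^d\prod_j(T/R_j)^{2(n-h)+4-8j}$.

$(i)$ One has $|E_\bR|\,|O(n)\cdot S^*_\bR|\lessapprox\mathcal V_\bR$.

$(ii)$ If $I\subset\R$ is a union of $\mathcal N$ intervals of length $\lessapprox R_1^2$, then
\[
|E_\bR|\,\big|O(n)\cdot\{g\in S^*_\bR:w\in I\}\big|\lessapprox\mathcal V_\bR\,\mathcal N\,R_1/R_2 .
\]
\end{Lem}

\begin{proof}
Weyl's integration formula, whose density is $c\prod_{i<j}(b_i^2-b_j^2)^2$, gives $|E_\bR|\lesssim\prod_{a<b}r_a^{-1}$. For a small $c>0$ let
\[
\Omega:=\{e^A:\ A\in\so(n),\ |A_{ab}|\le c\,r_a/r_b\text{ for }a<b\}.
\]
Its Haar measure is $|\Omega|\approx\prod_{a<b}r_a/r_b$. For any set $S$, integration of $\mathbf 1_{\Omega\cdot S}(k\cdot g)$ in $k$ and $g$ shows that
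\[
|O(n)\cdot S|\,|\Omega|\le|\Omega\cdot S| .
\]
For $A$ as in the definition of $\Omega$, the linear map $(x,u)\mapsto(Ax,[A,u])$ sends $S_\bR$ into $CS_\bR$. Thus $\Omega\cdot S_\bR\subset e^CS_\bR$. Part $(i)$ follows, because
\[
\frac{|E_\bR|\,|S_\bR|}{|\Omega|}\lesssim T^{n(n-1)/2}\prod_{a=1}^nr_a^{\,h-n-1+2a}=\mathcal V_\bR .
\]
The entry $[A,u]_{12}$ involves only products $A_{ac}u_{bc}$ with $a,b\le2<c$. On $S^*_\bR$ the action of $\Omega$ therefore changes $w$ by $\lessapprox TR_1^2/R_2$. So in $(ii)$ the range of $w$ has measure $\lessapprox\mathcal NTR_1^2/R_2$, in place of $TR_1$.
\end{proof}

\section{Decomposition of the Schr\"odinger kernel}\label{sec:dec}

\begin{Prop}\label{prop:upper}
On $G_{8,4}$ one has $\|p_z\|_1^2\lessapprox T^{63}\RR(T)$. On $G_{4,1}$ one has $\|p_z\|_1^2\lessapprox T^{11}$.
\end{Prop}

\begin{proof}
It suffices to estimate the norm in $L^1(\BB)$.

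\step{Step 1 -- A partition of unity}
Let $1=\sum_{k\in\{1,2,4,\dots\}}\psi_k$ be an even, non-negative Littlewood--Paley partition of $\R$. Thus $\psi_k$ is supported in $|s|\le2k$, and also in $|s|\ge k/2$ if $k>1$. For dyadic $k_1\ge\dots\ge k_{n/2}$ put $R_j:=T/k_j$ and
\[
\chi_\bR(\mu):=\sum_{(k_j')}\prod_j\psi_{k_j'}(Tb_j(\mu)),
\]
where $(k_j')$ runs through the distinct rearrangements of $(k_j)$. These functions add up to $1$. By Lemma \ref{lem:deriv}, the terms with $R_1<T^{-\eps}$ together contribute a function of negligible $L^2$-norm. There remain $O((\log T)^{n/2})$ pieces $K_\bR:=\chi_\bR(D_u)p_z$. Since $\supp\chi_\bR\subset E_\bR$, the same lemma gives
\begin{equation}\label{L2}
\|K_\bR\|_2^2\lesssim|E_\bR| .
\end{equation}

We check that $|\partial^\alpha\chi_\bR|\lesssim T^{|\alpha|}$. By inclusion--exclusion, $\chi_\bR$ is a polynomial of bounded degree and with bounded coefficients in the sums
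\[
\sum_jf(Tb_j)=\frac1{4\pi}\int\widehat f(s)\operatorname{tr}e^{sT\mu}\dd s,
\]
where $f$ is a product of at most $n/2$ of the $\psi_k$. Now $\int|\widehat f(s)|\,|s|^{|\alpha|}\dd s\lesssim1$, and Duhamel's formula gives $\|\partial^\alpha_\mu e^{sT\mu}\|\lesssim|sT|^{|\alpha|}$.

Observe also that
\begin{equation}\label{V}
\mathcal V_\bR\le T^{60}(R_2/R_1)^4\ \text{ on }G_{8,4},\qquad\mathcal V_\bR\le T^{10}(R_2/R_1)^2\ \text{ on }G_{4,1}.
\end{equation}

\step{Step 2 -- The case $R_2<8R_1$}
The Cauchy--Schwarz inequality, \eqref{L2} and Lemmas \ref{lem:influence} and \ref{lem:volume}$(i)$ give $\|K_\bR\|^2_{L^1(\BB)}\lessapprox T^d$, which is enough.

\step{Step 3 -- The case $R_2\ge8R_1$}
Put $R:=R_1$ and $\bR':=(R_2,\dots,R_{n/2})$. A point of $\supp\chi_\bR$ has the form $\mu=k(bJ\oplus\mu')k^{-1}$, with $1/2\le Rb\le2$ and $\|\mu'\|\le1/(4R)$. At such a point $\chi_\bR(\mu)=\psi_{k_1}(Tb)\chi_{\bR'}(\mu')$. By Weyl's formula, $\dd\mu=c\det(b^2+\mu'^2)\dd b\dd\mu'\dd k$. Hence $K_\bR=\Av f$, where
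\[
f=c\iint_{b>0}e^{i(bw+\la\mu',u'\ra)}q_z(b,y)\,(p^V_z)^{\mu'}(x')\,\psi_{k_1}(Tb)\chi_{\bR'}(\mu')\det(b^2+\mu'^2)\dd b\dd\mu' .
\]
By Lemmas \ref{lem:deriv} and \ref{lem:average}, we may replace $f$ by $f\Theta$.

Expanding the polynomial $\det(b^2+\mu'^2)$, we write $f$ as a bounded number of products $f_W\otimes f_V$, whose factors are $O(T^C)$. By Lemma \ref{lem:influence}, $f_V$ has negligible $L^2$-norm outside $O(m)\cdot S^*_{\bR'}$. By Lemma \ref{lem:deriv}, $f_W$ is negligible for $|y|\ge X:=T^\eps R$. By \eqref{laguerre}, for some $j\geq0$,
\[
f_W(y,w)=\sum_N\int_0^\infty e^{ib(w+T\lambda_N)}e^{-b\lambda_N}\Phi_N(b,y)\,b^j\,\psi_{k_1}(Tb)\dd b .
\]
The terms with $|N|>X$ have a negligible sum. In the other terms each $b$-derivative of the amplitude costs $O(X^2)$, by \eqref{lagder}. So $f_W$ is negligible unless $w$ belongs to
\[
I:=\bigcup_{|N|\le X}\{w:\ |w+T\lambda_N|\le T^\eps X^2\}.
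\]
On $I$ we have $|w|\le T^{1+4\eps}R$. We conclude that $f\Theta$, and hence $K_\bR$, has negligible $L^2$-norm on the complement in $\BB$ of $O(n)\cdot\{g\in S^*_\bR:w\in I\}$.

The set $I$ is covered by $\mathcal N$ intervals of length $\lessapprox R^2$. Here $\mathcal N\lessapprox R^3\RR(T)$ if $h=4$, by Lemma \ref{lem:cover}, and trivially $\mathcal N\lessapprox R$ if $h=1$. We now use \eqref{L2}, \eqref{V}, Lemma \ref{lem:volume}$(ii)$ and $R_2\le T$. They give $\|K_\bR\|_{L^1(\BB)}^2\lessapprox T^{63}\mathcal NR^{-3}$ on $G_{8,4}$, and $\|K_\bR\|_{L^1(\BB)}^2\lessapprox T^{11}\mathcal NR^{-1}$ on $G_{4,1}$.
\end{proof}

\section{Construction of the test functions}\label{sec:test}

The lower bounds will come from \eqref{pairing}. Let $d_1':=mh$, $d_2':=m(m-1)/2$ and $d':=d_1'+d_2'$.

\begin{Lem}\label{lem:slow}
For every $\delta\in(0,1)$ there is $\phi_V\in\mathscr S(G_{m,h})$ with the following properties.

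$(i)$ $\la p^V_z,\phi_V\ra\approx T^{d'/2}$.

$(ii)$ $|\partial_{x'}^\alpha\partial_{u'}^\beta\phi_V|\lesssim T^{-|\beta|}$, and $\phi_V^{\mu'}=0$ unless $|\mu'|\lesssim1/T$.

$(iii)$ Up to a function negligible in $\mathscr S$, $\phi_V$ is supported in
\[
Z_V:=\{|x'|\le CT,\ |u'|\le C_\delta T^2,\ \|u'^{-1}\|\le\delta T^{-2}\},
\]
where $C$ does not depend on $\delta$.
\end{Lem}

\begin{proof}
Let $f_l(s):=s\cot(\theta_ls)$ and $\Psi(x,\nu):=\frac14\sum_l\la f_l(i\nu)x^l,x^l\ra$ for $\nu\in\so(m)$. Work on a compact set where no eigenvalue of $i\nu$ is a pole of any $f_l$. There \eqref{mehler} gives
\[
(p^V_z)^{\nu/T}(Tx)=T^{-d_1'/2}a_T(x,\nu)\,e^{-iT\Psi(x,\nu)},
\]
where the $a_T$ are bounded in $\mathcal C^\infty$ and $|a_T|\approx1$.

Take $\nu=\bigoplus_j\nu_jJ$ with $\theta_1\nu_j=j\pi-\eta$, where $\eta>0$ is small and chosen so as to avoid the poles. Let $x^1$ have a unit component in each plane, and let $x^l=0$ for $l>1$. The diagonal blocks of $\nabla_\nu\Psi$ are $\frac14f_1'(\nu_j)J$, which have size $\approx\eta^{-2}$. The other blocks are controlled by divided differences of $f_1$ at $\pm\nu_i,\pm\nu_j$ with $i\ne j$, so they are $O(\eta^{-1})$. Hence $\|(\nabla_\nu\Psi)^{-1}\|<\delta/2$ for small $\eta$.

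By \cite[Proposition 6]{MM16}, which applies to every sub-Laplacian on a two-step group, $\det\nabla^2_\nu\Psi$ does not vanish identically. This determinant is meromorphic on the complexified space, so it vanishes on no real open set. Moving our point slightly, we get $(x^*,\nu^*)$ at which $\nabla^2_\nu\Psi$ is invertible, $|x^*|\le m$, and $u^*:=\nabla_\nu\Psi$ satisfies $\|(u^*)^{-1}\|<\delta/2$.

Let $\zeta_1,\zeta_2\ge0$ be bump functions with small supports around $x^*$ and $\nu^*$. Put
\[
\phi_V:=T^{(d_1'+3d_2')/2}\zeta_1(x'/T)\,\zeta_2(TD_{u'})p^V_z .
\]
Plancherel's theorem in $u'$ gives $(i)$. Furthermore
\[
\phi_V(Tx,T^2u)=c\,T^{d_2'/2}\zeta_1(x)\int e^{iT(\la\nu,u\ra-\Psi(x,\nu))}a_T(x,\nu)\zeta_2(\nu)\dd\nu .
\]
Properties $(ii)$ and $(iii)$ follow by stationary phase for $u$ near $u^*$, and by integration by parts elsewhere.
\end{proof}

From now on we suppose that
\begin{equation}\label{Rcases}
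R=1,\qquad\text{or}\qquad h=4\ \text{ and }\ R=\RR(T)/2\ge T^\eps .
\end{equation}
In the second case $R\lesssim T^{1/5}$, and the definition of $\RR$ gives
\begin{equation}\label{sep}
T|\lambda_N-\lambda_{N'}|\ge R^2\qquad\text{whenever }0<|N-N'|\le R .
\end{equation}

\begin{Lem}\label{lem:fast}
There is $\phi_W\in\mathscr S(G_{2,h})$, with Fourier transform in $w$ supported in $[1/(2R),2/R]$, such that $|\la p^W_z,\phi_W\ra|\approx R^{(3h+1)/2}$. If $R=1$, it is a fixed Schwartz function of $(y,w+T\lambda_0)$. In the second case of \eqref{Rcases}, up to a function negligible in $\mathscr S$,
\begin{equation}\label{wkb}
\phi_W(y,w)=\sum_{N\in\mathcal F}\big(A_Ne^{iR\varphi_N}\big)\Big(\frac yR,\frac{w+T\lambda_N}{R^2}\Big).
\end{equation}
Here $\mathcal F$ has diameter at most $R$ and consists of indices with $|N|\lesssim R$. The $A_N$ are supported in a fixed compact set. On a fixed neighbourhood of that set, $A_N$ and the real functions $\varphi_N$ are bounded in $\mathcal C^\infty$, and $1/2\le\partial_w\varphi_N\le2$.
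\end{Lem}

\begin{proof}
Let $\psi\ge0$ be a bump function with small support around $1$. If $R=1$, take
\begin{equation}\label{ground}
\phi_W(y,w):=\int e^{ib(w+T\lambda_0)}\Phi_0(b,y)\psi(b)\dd b .
\end{equation}
By \eqref{laguerre}, the pairing equals $\int(b/2\pi)^he^{-b\lambda_0}\psi(b)\dd b>0$.

In the second case let $\mathbf 1:=(1,\dots,1)$, and let $\zeta\ge0$ be a bump function on $\R^h$ with small support around $\frac\pi4\mathbf 1$. Replace $z\theta_lb$ by $s-i\vartheta_l$ in \eqref{mehler} and \eqref{laguerre}, and let $s\downarrow0$. This gives
\begin{align*}
\widetilde\Phi_N(b,y):={}&\sum_{N'}\widehat\zeta(2N-2N')\,\Phi_{N'}(b,y)\\
={}&\int\zeta(\vartheta)\,e^{-i(2N+\mathbf 1)\cdot\vartheta}\prod_l\frac{ib}{4\pi\sin\vartheta_l}\,e^{-\frac{ib}4|y^l|^2\cot\vartheta_l}\dd\vartheta .
\end{align*}
With $\mathcal F:=\{N:|N-R\mathbf 1|\le cR\}$ and $c$ small, define
\[
\phi_N(y,w):=R^{3(h+1)/2}\!\int e^{ibw}\widetilde\Phi_N(b,y)\psi(Rb)\dd b,\quad\phi_W(y,w):=\sum_{N\in\mathcal F}\phi_N(y,w+T\lambda_N).
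\]

The function $\phi_N(Ry,R^2w)$ is $R^{(h+1)/2}$ times an oscillatory integral in $(\beta,\vartheta)=(Rb,\vartheta)$. Its amplitude is fixed, and its phase is $R$ times
\[
\beta\Big(w-\frac14\sum_l|y^l|^2\cot\vartheta_l\Big)-\frac{2N}R\cdot\vartheta .
\]
For $N/R=\mathbf 1$, the point $(1,\frac\pi4\mathbf 1)$ is critical exactly when $w=h$ and $|y^l|=2$ for all $l$. The Hessian there is
$\left(\begin{smallmatrix}0&2\cdot\mathbf 1^{\mathsf T}\\2\cdot\mathbf 1&-4I\end{smallmatrix}\right)$,
which is invertible. Near this compact set of $(y,w)$ stationary phase applies, and $\partial_w\varphi_N$ is the critical value of $\beta$. Away from it, provided that $c$ and the supports are small, the gradient of the phase is $\gtrsim1+|w|+|y|^2$, and we integrate by parts. Since $R\ge T^\eps$, this proves \eqref{wkb}.

By orthogonality, $\la p^W_z,\phi_W\ra$ equals
\[
R^{3(h+1)/2}\sum_{N\in\mathcal F}\sum_{N'}\overline{\widehat\zeta(2N-2N')}\int\Big(\frac b{2\pi}\Big)^he^{-b\lambda_{N'}}e^{iTb(\lambda_{N'}-\lambda_N)}\psi(Rb)\dd b .
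\]
The terms with $|N-N'|>R$ are negligible by the decay of $\widehat\zeta$. Those with $0<|N-N'|\le R$ are negligible by \eqref{sep} and integration by parts. The $\approx R^h$ diagonal terms of the sum are positive and of size $R^{-h-1}$.
\end{proof}

\begin{Prop}\label{prop:sup}
If $\delta$ is small enough, then $|\Av(\phi_W\otimes\phi_V)|\lessapprox R^mT^{-2m}$ on $\BB$.
\end{Prop}

\begin{proof}
We first find the rotations that contribute, and then use the oscillation.

\step{Step 1 -- Localisation of the rotation}
By Lemmas \ref{lem:slow} and \ref{lem:fast}, $f:=\phi_W\otimes\phi_V$ satisfies the hypotheses of Lemma \ref{lem:average}. So we may replace $f$ by $f\Theta$. After a negligible term is discarded, $f\Theta$ is supported in
\[
Z:=\{|y|\le T^\eps R,\ |w|\le CTR,\ |v|\le CT^{1+2\eps}R,\ (x',u')\in Z_V\}.
\]
This set is invariant under $O(W)\times O(V)$. Since the average is $O(n)$-invariant, it suffices to estimate it at points $g=(x,u)\in Z$.

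Suppose that also $k\cdot g\in Z$, and let $e\in k^{-1}W$ be a unit vector with component $e_V$ in $V$. Then $|ue|\lessapprox TR$, while $|ue|\ge T^2|e_V|-|v|$. Thus $|e_V|\lessapprox R/T$. Consequently
\begin{equation}\label{chart}
k=\exp\begin{pmatrix}0&A\\-A^{\mathsf T}&0\end{pmatrix}k_0,\qquad k_0\in O(W)\times O(V),\quad A\in\R^{2\times m},\quad|A|\lessapprox R/T .
\end{equation}
These rotations have Haar measure $\lessapprox(R/T)^{2m}$. This proves the proposition when $R=1$.

\step{Step 2 -- Rescaling}
In the coordinates \eqref{chart}, Haar measure is a smooth function of $A$ times $\dd A\dd k_0$. Fix $k_0$ and absorb it into $g$. Put $A=Ra/T$ and insert a smooth cut-off to a ball $|a|\lessapprox1$. We must show that the integral in $a$ is $\lessapprox R^{-m}$.

Let $y(a),w(a),\dots$ be the coordinates of $k\cdot g$, and put $\bar x:=x'/T$ and $\bar u:=u'/T^2$. The exponential in \eqref{chart} has diagonal blocks $I+O(|A|^2)$ and upper right block $A+O(|A|^3)$. Therefore
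\begin{equation}\label{expand}
\begin{aligned}
y(a)/R&=y/R+a\bar x+O(T^{-1/2}),\\
w(a)/R^2&=w/R^2+\ell(a)+(a\bar ua^{\mathsf T})_{12}+O(T^{-1/2}),
\end{aligned}
\end{equation}
where $\ell$ is linear and $|\ell|\lessapprox1$. Likewise
\[
|x'(a)-x'|\lessapprox R^2/T,\qquad|u'(a)-u'|\lessapprox R^2,\qquad|v(a)|\lessapprox TR .
\]
All these estimates hold for complex $a$, hence also for the derivatives in $a$. By Lemma \ref{lem:slow}$(ii)$, each $a$-derivative of the factor $\phi_V\Theta$ costs $\lessapprox1$. The function $w(a)$ varies by $\lessapprox R^2$, so by \eqref{sep} only $\lessapprox1$ terms of \eqref{wkb} contribute. Fix one of them, and write $\bar y(a):=y(a)/R$ and $\bar w(a):=(w(a)+T\lambda_N)/R^2$.

\step{Step 3 -- The stationary set}
The phase is $R\Psi$, where $\Psi(a):=\varphi_N(\bar y(a),\bar w(a))$. Apply Lemma \ref{lem:nonstat} with $\Lambda=T^{C\eps}R^{1/2}$. Up to a negligible error, the integral is bounded by a constant times the measure of
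\[
\Sigma:=\{a\text{ in the support of the amplitude}:\ |\nabla\Psi(a)|\le\eta\},\qquad\eta:=T^\eps\Lambda/R\lessapprox R^{-1/2}.
\]
If $\eta>1$, then $R\lessapprox1$ and the trivial bound suffices. Let $\eta\le1$. We have
\[
\nabla\Psi/\partial_w\varphi_N=\nabla\bar w+\Gamma(\bar y,\bar w)\nabla\bar y,\qquad\Gamma:=\nabla_y\varphi_N/\partial_w\varphi_N .
\]
The function $\Gamma$ is bounded and Lipschitz on $\supp A_N$. In the rest of the proof $C$ is independent of $\delta$. By \eqref{expand} we have $|\nabla\bar y|+|\nabla^2\bar y|\le C$, and so $|\nabla\bar w|\le C$ on $\Sigma$. Since $\nabla\bar w$ is affine up to $O(T^{-1/2})$, this bound also holds on the segment joining two points $a,\tilde a\in\Sigma$. Thus $|\bar w(a)-\bar w(\tilde a)|\le C|a-\tilde a|$, and it follows that
\[
|\nabla\bar w(a)-\nabla\bar w(\tilde a)|\le C\eta+C|a-\tilde a| .
\]
On the other hand, $\nabla^2\bar w=\left(\begin{smallmatrix}0&\bar u\\\bar u^{\mathsf T}&0\end{smallmatrix}\right)+O(T^{-1/2})$ and $\|\bar u^{-1}\|\le\delta$. So the left-hand side is at least $|a-\tilde a|/(2\delta)$. For small $\delta$ we conclude that $\Sigma$ has diameter $O(\eta)$, whence $|\Sigma|\lessapprox R^{-m}$.
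\end{proof}

\section{\texorpdfstring{$L^p$}{Lp}-results}\label{sec:Lp}

\subsection{The Schr\"odinger group}

\begin{Th}\label{thm:schr}
For every $\theta\in(0,\infty)^4$, the sub-Laplacian $L_\theta$ on $G_{8,4}$ satisfies
\[
\|e^{-(1-iT)L_\theta}\|_{L^1\to L^1}=T^{63/2+o(1)}\,\RR(T)^{1/2},\qquad T\to\infty .
\]
In particular, $\sigma(L_\theta)=63/2+1/(2\widehat\omega(\theta)+4)$.
\end{Th}

\begin{proof}
The upper bound is Proposition \ref{prop:upper}. For the lower bound, take $R=\RR(T)/2$ if this number is at least $T^\eps$, and $R=1$ otherwise. Here $m=6$ and $d'=39$. The function $\phi:=\Av(\phi_W\otimes\phi_V)$ is $O(T^C)$ everywhere. By \eqref{pairing} and Section \ref{sec:test},
\[
R^{13/2}T^{39/2}\approx|\la p_z,\phi\ra|\lessapprox R^6T^{-12}\|p_z\|_1+T^{-1}.
\]
As $\eps$ is arbitrary, the first claim follows. The second is then given by \eqref{limsup}.
\end{proof}

\subsection{The wave propagator and spectral multipliers}

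Let $L_0$ be the sub-Laplacian on $G_{4,1}$ with coefficient $1$. Adding it to another sub-Laplacian turns the Schr\"odinger exponent of the latter into a threshold.

\begin{Prop}\label{prop:product}
Let $L$ be a sub-Laplacian on a stratified group $H$. Then on $H\times G_{4,1}$
\[
\sw(L+L_0)=\sm(L+L_0)=\sigma(L)+6 .
\]
\end{Prop}

\begin{proof}
The heat kernel of $L+L_0$ is a tensor product. So Proposition \ref{prop:upper} gives $\sigma(L+L_0)\le\sigma(L)+11/2$. By Lemma \ref{lem:compare}$(i)$, it remains to prove that $\sw(L+L_0)\ge\sigma(L)+6$.

\step{Step 1 -- Test functions that separate the times}
On $G_{4,1}$ we have $m=2$, $d'=3$ and $\lambda_0=1$. For an integer $\tau\in[T,2T]$, let $\phi_W^\tau$ and $\phi_V^\tau$ be the functions of Section \ref{sec:test}, with $R=1$ and with $\tau$ in place of $T$. Put $\phi^\tau:=\Av(\phi^\tau_W\otimes\phi^\tau_V)$. The $\phi_W^\tau$ are integer translates of one Schwartz function, so $\sum_\tau|\phi_W^\tau\otimes\phi_V^\tau|\lesssim1$. We apply Lemma \ref{lem:average} to each term and then use \eqref{chart}. This gives
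\begin{equation}\label{sumsup}
\sum_\tau|\phi^\tau|\lessapprox T^{-4}\quad\text{on }\BB .
\end{equation}

By \eqref{ground} and the spectral theorem, for $s\in\R$,
\[
\la p^W_{1-is},\phi^\tau_W\ra=\int e^{i(s-\tau)b}\,\frac{be^{-b}\psi(b)}{2\pi}\dd b,\qquad\la p^V_{1-is},\phi^\tau_V\ra=\int_0^\infty e^{i(s-\tau)\lambda}\dd\mathfrak m_\tau(\lambda).
\]
Here $\mathfrak m_\tau$ is the complex spectral measure of the pair $(p^V_{1-i\tau},\phi^\tau_V)$, and $\int\dd\mathfrak m_\tau\approx T^{3/2}$. The function $\phi_V^\tau$ has central frequencies $O(1/T)$ and $L^2$-norm $O(T^2)$. Hence
\[
\int e^{\lambda/2}\dd|\mathfrak m_\tau|\le\|\mathbf 1_{[-C/T,C/T]}(D_{u'})p^V_{1/2}\|_2\,\|\phi_V^\tau\|_2\lesssim T^{3/2}.
\]
By \eqref{pairing} we can therefore write
\begin{equation}\label{eta}
\la p_{1-is},\phi^\tau\ra=T^{3/2}\int e^{i(s-\tau)\lambda}\eta_\tau(\lambda)\dd\lambda .
\end{equation}
The functions $\eta_\tau$ are convolutions of $T^{-3/2}\mathfrak m_\tau$ with a fixed bump. They are bounded in $\mathcal C^\infty$ and supported in $[1/2,\infty)$, and they satisfy $|\eta_\tau(\lambda)|\lesssim e^{-\lambda/2}$ and $\int\eta_\tau\approx1$. Thus there are constants $c_0,C_0>0$ and points $\xi_\tau\in[1/2,C_0]$ such that $|\eta_\tau|\ge c_0$ on $[\xi_\tau-c_0,\xi_\tau+c_0]$.

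\step{Step 2 -- Testing the wave kernel}
Let $c_1>0$ be small in terms of $c_0$ and $C_0$. By the pigeonhole principle, there are $\xi^*\in[1/2,C_0]$ and a set $\mathcal T$ of $\gtrsim T$ integers $\tau\in[T,(1+c_1)T]$ for which $|\xi_\tau-\xi^*|\le c_1$. Put $t:=2T(1+\xi^*)^{1/2}$, and fix $\chi\in\mathcal C_c^\infty(0,\infty)$ equal to $1$ on $[1,C_0+2]$. Let $K$ be the kernel of $F_t(L+L_0)$.

Pair $K$ with $\phi^\tau$ in the second variable. By \eqref{subord} and \eqref{eta}, the result is the kernel on $H$ of $M_\tau(L)$, where
\begin{align*}
M_\tau(\xi)&=T^{3/2}\int F_t(\xi+\lambda)\,e^{(1-i\tau)\lambda}\eta_\tau(\lambda)\dd\lambda\\
&=T^{3/2}e^{i\tau\xi}\int e^{i(t\sqrt\lambda-\tau\lambda)}\chi(\lambda)\,e^{\lambda-\xi}\eta_\tau(\lambda-\xi)\dd\lambda .
\end{align*}
The phase has one critical point, $\lambda=(t/2\tau)^2=1+\xi^*+O(c_1)$, and it is non-degenerate. So for $\tau\in\mathcal T$ and $|\xi-1|\le2c_1$ we have $M_\tau(\xi)=Te^{i\tau\xi}B_\tau(\xi)$, where the $B_\tau$ are bounded in $\mathcal C^\infty$ and $|B_\tau|\gtrsim1$.

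Fix a real non-zero $\beta\in\mathcal C_c^\infty(1-c_1,1+c_1)$. The functions $\beta(\tau\xi/T)/B_\tau(\xi)$ are bounded in $\mathcal C_c^\infty$. By scaling,
\[
\|e^{iTL}\beta(L)\|=\|e^{i\tau L}\beta(\tau L/T)\|\lesssim T^{-1}\|M_\tau(L)\|,\qquad\tau\in\mathcal T .
\]
By \eqref{gauss} and \eqref{subord}, $K$ has negligible $L^1$-norm outside $H\times\BB$. Summing over $\mathcal T$ and using \eqref{sumsup}, we get
\[
T^2\|e^{iTL}\beta(L)\|\lesssim\int|K|\sum_\tau|\phi^\tau|\lessapprox T^{-4}\|K\|_1+T^{-1}.
\]
Since $t\approx T$, Lemma \ref{lem:compare}$(ii)$ gives $\sigma(L)\le\sw(L+L_0)-6$.
\end{proof}

Combining Theorem \ref{thm:schr} with Proposition \ref{prop:product}, we obtain our main theorem.

\begin{Th}\label{thm:main}
Let $G:=G_{8,4}\times G_{4,1}$, a two-step group with $d=70$ and $Q=104$. For $\theta\in(0,\infty)^4$ let $\mathscr L_\theta:=L_\theta+L_0$. Then
\[
\sw(\mathscr L_\theta)=\sm(\mathscr L_\theta)=\frac{75}2+\frac1{2\,\widehat\omega(\theta)+4}.
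\]
\end{Th}

\begin{Rem}
The value is $37.5$ whenever the $\theta_l$ are linearly dependent over $\Q$. It is $37.6$ for almost every $\theta$. It is also $37.6$ for $\theta=(1,2^{1/4},2^{1/2},2^{3/4})$, where taking the field norm gives $|N\cdot\theta|\gtrsim|N|^{-3}$.
\end{Rem}

\begin{Rem}
Let $s(p)$ be defined by \eqref{wave}, with $L^p$ in place of $L^1$. Interpolation and the proof of Lemma \ref{lem:compare} give
\[
\sw-2Q/p'\le s(p)\le2\,\sw\,(1/p-1/2),\qquad1<p<2 .
\]
So for $p$ close to $1$, and by duality for large $p$, the loss of derivatives in $L^p$ also separates the values of $\theta$ in the previous remark. The same proof shows that $\sm(\mathscr L_\theta)$ is unchanged if weak type $(1,1)$ is replaced by boundedness on $L^p$ for all $1<p<\infty$.
\end{Rem}

\section{The range of the threshold}\label{sec:range}

\begin{Th}\label{thm:range}
$(i)$ For each $s\in[37.5,\,37.6]$, the set of $\theta$ with $\sw(\mathscr L_\theta)=\sm(\mathscr L_\theta)=s$ is dense in $(0,\infty)^4$.

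$(ii)$ For each $\gamma\in(1/2,1)$ there is a sub-Laplacian on a two-step stratified group for which $\sw=\sm=\gamma d$. Consequently, the values of $\sm/d$ on two-step groups form exactly the interval $[1/2,1)$, and the supremum of $\sm/Q$ is $1/2$.
\end{Th}

We need two lemmas. The first lets us prescribe the scales at which $\RR$ is large.

\begin{Lem}\label{lem:khin}
Let $\kappa\in[0,1/5]$ and let $\mathcal T\subset[2,\infty)$ be unbounded. For a dense set of $\theta\in(0,\infty)^4$,
\[
\limsup_{T\to\infty}\frac{\log\RR(T)}{\log T}=\limsup_{T\to\infty,\ T\in\mathcal T}\frac{\log\RR(T)}{\log T}=\kappa .
\]
\end{Lem}

\begin{proof}
For $\kappa=0$ take $\theta$ rational. Let $\kappa>0$. Start from any open ball $U_1$ in $(0,\infty)^4$ and a primitive $N_1\in\Z^4$ such that $N_1^\perp$ meets $U_1$. We construct primitive vectors $N_i$, times $t_i\in\mathcal T$ increasing to $\infty$, and open balls $U_i$ that meet $N_i^\perp$, with $\overline{U_{i+1}}\subset U_i$. Writing $t:=t_{i+1}$ and $X:=t^\kappa$, we require for all $\theta\in U_{i+1}$ that
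\begin{equation}\label{kh}
|N_{i+1}|\le X,\qquad|N_i\cdot\theta|<X^2/t,\qquad\RR(t)>X^{1-1/i}.
\end{equation}
Any $\theta\in\bigcap_i U_i$ then has the stated property. Indeed, for $i\geq2$ and $t_i\le T\le t_{i+1}$, the vector $N_i$ shows that
\[
\RR(T)\le\max\big(t_i^\kappa,\ (Tt_{i+1}^{2\kappa-1})^{1/2}\big)\le T^\kappa .
\]

In the inductive step, constants may depend on $i$ but not on $t$. Complete $N_i$ to a basis $N_i,M_1,M_2,M_3$ of $\Z^4$. Choose $\theta'\in U_i\cap N_i^\perp$ such that the numbers $M_j\cdot\theta'$ form a $\Q$-basis of $\Q(2^{1/3})$. Taking norms, we get $|N\cdot\theta'|\gtrsim|N|^{-2}$ for all $N\notin\Z N_i$.

Let $t\in\mathcal T$ be large. Dirichlet's theorem gives a primitive $N_{i+1}$ in the span of the $M_j$, with $|N_{i+1}|\le X$ and $|N_{i+1}\cdot\theta'|\lesssim X^{-2}$. Necessarily $|N_{i+1}|\approx X$. The angle between $N_{i+1}$ and the line $\R N_i$ is bounded below, and $X^2/t\le X^{-3}$. So there is $\theta''=\theta'+O(X^{-3})$ in $U_i$ with
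\[
N_{i+1}\cdot\theta''=0,\qquad N_i\cdot\theta''=X^2/(2t).
\]
If $c$ is small, $|N|\le cX$ and $N\notin\Z N_i$, then $|N\cdot\theta''|\ge X^{-2}\ge X^2/t$. Hence $\mathcal R_{\theta''}(t)\gtrsim X$. For large $t$, \eqref{kh} therefore holds at $\theta''$. By continuity it holds on a small ball $U_{i+1}$ around $\theta''$.
\end{proof}

The second lemma provides groups whose Schr\"odinger exponent is close to $d$. In it, $m$ and $n$ are arbitrary positive integers with $n>m^2+m+1$. Let $H_{m,n}$ be the two-step group whose first layer is $\Cx^{m+n}$ with its Euclidean structure, and whose brackets are defined by the real vector space of skew maps
\[
i\begin{pmatrix}\nu I_m&B\\B^*&\nu I_n\end{pmatrix},\qquad\nu\in\R,\quad B\in\Cx^{m\times n}.
\]
Thus $(\nu,B)$ is the variable dual to the second layer, and $\dim H_{m,n}=2mn+2m+2n+1$.

\begin{Lem}\label{lem:large}
The sub-Laplacian of $H_{m,n}$ satisfies $\|p_z\|_1\gtrsim T^{2mn-m^2}$.
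\end{Lem}

\begin{proof}
Let $s_1,\dots,s_m$ be the singular values of $B$. At $\nu=1$ the Hermitian matrix above has eigenvalues $1\pm s_j$, and $1$ with multiplicity $n-m$. Integrating Mehler's formula \cite[Proposition 4]{MM16} over the first layer, we find that
\[
F(B):=(\cosh z)^{m-n}\prod_{j=1}^mf(s_j),\qquad f(s):=\frac1{\cosh(z(1-s))\cosh(z(1+s))},
\]
is the Fourier transform of a function of $L^1$-norm at most $\|p_z\|_1$. The Fourier transform of $e^{i\lambda|B|^2}$ has constant modulus $c\lambda^{-mn}$. Hence
\begin{equation}\label{chirp}
\|p_z\|_1\gtrsim\lambda^{mn}\Big|\int F(B)e^{i\lambda|B|^2}\dd B\Big| .
\end{equation}
We take $\lambda:=\ell(1+T^2)/(2\pi)$, where $\ell$ is a large constant.

The singular values have density $c\prod_js_j^{2(n-m)+1}\prod_{i<j}(s_i^2-s_j^2)^2$, and $|\cosh z|\approx1$. By Andr\'eief's identity, the modulus of the integral in \eqref{chirp} is comparable to that of $\det(I_{i+j})_{i,j=0}^{m-1}$, where
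\[
I_j:=\int_0^\infty(s^2-1)^js^{2(n-m)+1}f(s)\,e^{i\lambda s^2}\dd s .
\]

The poles of $f$ are the points $\pm\alpha_k$, $k\in\Z$, where
\[
\alpha_k:=1+\pi\big(k+\tfrac12\big)\frac{i-T}{1+T^2}.
\]
Let $k^*:=\lfloor T^{1/2}\rfloor$ and $\eta:=\pi k^*/(1+T^2)$. Move the contour to $[0,i\eta]\cup(i\eta+[0,\infty))$. The new contour stays at distance $\gtrsim T^{-2}$ from the poles, so $|f|\lesssim T^2$ on it. On its horizontal part, $|e^{i\lambda s^2}|=e^{-\ell k^*\operatorname{Re}s}$. The poles crossed are the $\alpha_k$ with $0\le k<k^*$, and they satisfy $\alpha_k=1+O(T^{-1/2})$. Therefore
\[
I_j=\sum_{0\le k<k^*}c_k(\alpha_k^2-1)^j+O(T^{1+m-n}),\qquad|c_k|\approx T^{-1}e^{-\ell(k+1/2)\operatorname{Re}\alpha_k}.
\]
By the Cauchy--Binet formula,
\[
\det(I_{i+j})=\sum_{0\le k_1<\dots<k_m<k^*}\ \prod_ic_{k_i}\prod_{i<j}(\alpha_{k_i}^2-\alpha_{k_j}^2)^2+O(T^{1+m-n}).
\]
With constants independent of $\ell$, the general term has modulus comparable to
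\[
T^{-m^2}\prod_{i<j}(k_i-k_j)^2\,\exp\Big(-\ell(1+o(1))\sum_i\big(k_i+\tfrac12\big)\Big).
\]
For large $\ell$, the term with $k_i=i-1$ dominates the sum of all the others. Since $n>m^2+m+1$, the determinant has modulus $\gtrsim T^{-m^2}$. The lemma now follows from \eqref{chirp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
Part $(i)$ follows from Theorem \ref{thm:main}, \eqref{limsup} and Lemma \ref{lem:khin}.

For $(ii)$, fix $m$ with $m/(m+1)>\gamma$. Let $\sigma_H$ and $d_H$ be the Schr\"odinger exponent and the dimension of $H_{m,n}$. By Lemma \ref{lem:large}, we can choose $n$ so large that $\sigma_H-\gamma d_H>310$. Let $\mathcal T$ be a sequence along which the upper limit defining $\sigma_H$ is attained. For $\kappa\in[0,1/5]$, choose $\theta$ by Lemma \ref{lem:khin}. For an integer $k\ge0$ consider
\[
G:=H_{m,n}\times(G_{8,4})^5\times\R^k\times G_{4,1},\qquad d=d_H+310+k .
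\]
We equip $G$ with the sum of the sub-Laplacians of its factors, using $L_\theta$ on each copy of $G_{8,4}$.

The norm $\|p_z\|_1$ is multiplicative under products, and on $\R$ it equals $(1+T^2)^{1/4}$. Theorem \ref{thm:schr} and Proposition \ref{prop:product} therefore give
\[
2\sw=2\sm=2\sigma_H+5(63+\kappa)+k+12 .
\]
So it suffices to find $k$ such that
\[
2\gamma(d_H+310+k)-2\sigma_H-327-k\in[0,1].
\]
The left-hand side is negative for $k=0$, and it increases in steps of $2\gamma-1\in(0,1)$. Such a $k$ therefore exists.

The value $\sm/d=1/2$ is taken on the Heisenberg group \cite{MS94,He}. Values outside $[1/2,1)$ are excluded by \eqref{MM}. Finally, $\sm/(2d)\le\sm/Q<1/2$ gives the last assertion.
\end{proof}

\end{document}
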